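\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\hP}{\widehat{\mathbf P}}
\newcommand{\hE}{\widehat{\mathbf E}}
\newcommand{\hphi}{\widehat\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\en}{\mathfrak e}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\argmax}{argmax}

\title{Critical singularity and absolutely continuous spectrum\\ in sparse random graphs}
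\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coste and Salez proved that the limiting spectral measure of the Erd\H{o}s--R\'enyi graph with mean degree $c$ has extended states at zero if $c>e$, and none if $c<e$. We settle the case $c=e$: the mass of $[-\eps,\eps]\setminus\{0\}$ is equivalent to $K|\log\eps|^{-12}$, with $K$ explicit. For $c>e$, we show that the density at zero exists, is positive and finite, and is carried by absolutely continuous spectrum of the Poisson--Galton--Watson tree. Such spectrum was known to exist only for large $c$; we prove that it exists for all $c>c_0$, with $c_0<e$. The first two results are obtained for unimodular Galton--Watson trees, and they complete the classification of the degree distributions with extended states at zero.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the spectrum of unimodular Galton--Watson trees near the origin: how much mass it carries, and of what type. We begin with the case that motivates the problem.

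\subsection{Two questions on the Erd\H{o}s--R\'enyi graph}

As $n\to\infty$, the eigenvalue distribution of the Erd\H{o}s--R\'enyi graph $G(n,c/n)$ converges to the expected spectral measure $\mu_c$ of the Poisson--Galton--Watson tree with mean offspring $c$ \cite{BL}. For a measure $\mu$, put $\mu^\star=\mu-\mu(\{0\})\delta_0$ and $I_\eps=[-\eps,\eps]$. One says that $\mu$ has \emph{extended states at zero} unless $\mu^\star(I_\eps)=o(\eps)$ as $\eps\to0$. Bauer and Golinelli \cite{BG} predicted that these appear at $c=e$. Coste and Salez \cite{CS} proved their absence for $c<e$ and their presence for $c>e$. They left the threshold itself open.

\begin{question}
Does $\mu_e$ have extended states at zero?
\end{question}

Extended states in this sense are compatible with a purely singular spectrum. Arras and Bordenave \cite{AB} obtained absolutely continuous spectrum for $c$ large enough. They named two candidates for its threshold: $e$, and the value $1.42$ predicted in physics \cite{Har}.

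\begin{question}
Does the tree have absolutely continuous spectrum for every $c>e$? Is $e$ the threshold?
\end{question}

We answer both questions. Below, $\mathrm B$ is Euler's Beta function, and $\mu_c^\ac$ is the expectation of the absolutely continuous part of the spectral measure at the root.

\begin{theorem}[Erd\H{o}s--R\'enyi graphs]\label{th:er}\leavevmode
\begin{enumerate}
\item As $\eps\to0$, \ $\displaystyle\mu_e^\star(I_\eps)\sim\frac{\zeta(3)^4\,\mathrm B(\frac14,\frac1{12})^{12}}{6144\,e}\,|\log\eps|^{-12}$.
\item For $c>e$, there is $\rho_c\in(0,\infty)$ such that $\mu_c^\star(I_\eps)\sim\mu_c^\ac(I_\eps)\sim\rho_c\eps$.
\item There is $c_0<e$ such that, for all $c>c_0$, the tree has absolutely continuous spectrum almost surely on the event that it is infinite.
\end{enumerate}
\end{theorem}

The critical measure thus has a logarithmic spike, of the kind found by Dyson \cite{Dys} in disordered chains.

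\subsection{General framework}

\paragraph{Unimodular Galton--Watson trees.}
Let $\pi$ be a law on $\mathbb N$ with finite mean $d$ and $\pi_0+\pi_1<1$. Let $\varphi$ be its generating series and $\hphi=\varphi'/d$. Under $\PP$, the root $o$ has offspring distribution $\pi$, and all other vertices reproduce according to $\hphi$. Under $\hP$, the root also reproduces according to $\hphi$.

\paragraph{Spectral measures.}
The adjacency operator $A$ of the tree is almost surely essentially self-adjoint. Let $\mu_o$ be its spectral measure at the root, and set $\mu=\EE[\mu_o]$ and $\mu^\ac=\EE[\mu_o^\ac]$. There is a deterministic set $\Sigma\subset\R$ such that, almost surely on infinite trees, the density of $\mu_o^\ac$ is positive exactly on $\Sigma$, up to null sets. The argument is recalled in Section \ref{sec:avg}.

\paragraph{State of the art.}
The atom at zero was computed in \cite{BLS}, and a continuous part of $\mu$ was found in \cite{BSV}. The known proofs that $\Sigma$ has positive measure \cite{Kel,Bor,AB} require the offspring distribution to be concentrated around its mean. In the other direction, Becker and Oltman \cite{BO} recently showed that $\Sigma$ is null for barely supercritical percolation on regular trees. As far as we know, \cite{CS} remains the best result on the behavior of $\mu^\star$ at zero.

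\subsection{Results}

By \cite{BLS}, the atom $m_0=\mu(\{0\})$ is the maximum on $[0,1]$ of
\[
M(z)=\varphi(z)+(1-z)\varphi'(z)+\varphi(1-\hphi(z))-1 .
\]
Let $z_\star\in(0,1)$ be the solution of $z=1-\hphi(z)$. Coste and Salez introduced the conditions
\[
\text{(i)}\quad\argmax M=\{z_\star\},\qquad\qquad\text{(ii)}\quad\hphi'(z_\star)\ne1,\ \text{ equivalently }M''(z_\star)\neq0 .
\]
They proved that $\mu^\star(I_\eps)=o(\eps^2)$ when both hold, and that there are extended states at zero when (i) fails. In the remaining case, $M$ is analytic near $z_\star$ and not constant. Hence $m_0-M(z_\star+u)\sim au^{2r}$ for some $a>0$ and some integer $r\ge2$.

\begin{theorem}[Critical singularity]\label{th:crit}
Suppose that (i) holds and (ii) fails. Put $\gamma=\frac{6r}{2r-3}$ and $\kappa=\frac13\zeta(3)\varphi'''(z_\star)$. Then $\kappa>0$ and
\[
\mu^\star(I_\eps)\sim K|\log\eps|^{-\gamma},\qquad K=\left(\frac{(2\kappa)^{1/3}}{2r\,a^{1/(2r)}}\,\mathrm B\Big(\frac1{2r},\frac1\gamma\Big)\right)^{\gamma}.
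\]
\end{theorem}

\begin{corol}[Classification]
The measure $\mu$ has no extended states at zero if and only if (i) and (ii) both hold.
\end{corol}

The next result concerns the non-degenerate way for (i) to fail:
\[
\text{(iii)}\quad\argmax M=\{z_-,z_+\},\qquad z_-<z_+,\qquad\hphi'(z_+)<\infty,\qquad\hphi'(z_-)\hphi'(z_+)<1 .
\]

\begin{theorem}[Absolutely continuous spectrum at zero]\label{th:super}
Under (iii), there is $\rho\in(0,\infty)$ such that $\mu^\star(I_\eps)\sim\mu^\ac(I_\eps)\sim\rho\eps$. Moreover, $\Sigma$ has Lebesgue density $1$ at zero.
\end{theorem}

\begin{theorem}[At and below the critical point]\label{th:below}
Let $\pi$ be Poisson with mean $c$. If $c=e$, then $\Sigma$ has Lebesgue density $1$ at zero. For all $c$ close enough to $e$, the set $\Sigma$ has positive measure.
\end{theorem}

We do not prove that $\Sigma$ contains an interval, and our $c_0$ is not explicit.

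Let us deduce Theorem \ref{th:er}. Take $\varphi(z)=\hphi(z)=e^{c(z-1)}$. For $c=e$, condition (i) holds \cite{CS}, with $z_\star=1-1/e$. Expanding $M'(z)=\varphi''(z)\big(1-z-\hphi(1-\hphi(z))\big)$ gives $r=2$ and $a=e^3/24$. Also $\varphi'''(z_\star)=e^2$, and the first claim follows. For $c>e$, the function $M$ has two maximizers, exchanged by $1-\hphi$ \cite[Section 1.3]{CS}. The numbers $x_\pm=\hphi'(z_\pm)$ satisfy $x_\pm=ce^{-x_\mp}$, so their logarithmic mean is $1$. Their geometric mean is smaller, which gives (iii). Theorems \ref{th:super} and \ref{th:below} yield the other two claims.

\paragraph{Methods and sources.}
We show that the distribution function $F$ of the logarithm of the resolvent minimizes an energy close to $\int V(F)+\kappa F'^3$, for an explicit potential $V$. We then analyze the minimizer by cutting and pasting, in the manner of Modica and Mortola \cite{MM}. The starting point is the Bethe free energy of the monomer--dimer model \cite{ZM,AC}. A related continuum limit, also involving $\zeta(3)$, governs the series--parallel graph \cite{CDS,Mor}; those results are not used here. For absolute continuity, we borrow from Aizenman, Sims and Warzel \cite{ASW} and from Denisov \cite{Den} the idea of combining the harmonicity of the log-resolvent with Jensen's inequality. They perturb a regular tree. Our reference is the resolvent of the random tree itself, on the imaginary axis.

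\section{Main ingredients}

We recall the facts needed from \cite{CS}, and then develop three tools. Throughout, $t=e^{-L}$. The constants $C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $\pi$.

\subsection{Local recursion}

Removing the edge between $o$ and a neighbor $x$ leaves a tree $T_x$ rooted at $x$ and a tree $T_x'$ rooted at $o$. Quantities computed on them carry the index $x$, without or with a prime. Under $\PP$,
\begin{equation}\label{mtp}
\EE\sum_{x\sim o}h(T_x,T_x')=d\iint h\,d\hP\,d\hP=\EE\sum_{x\sim o}h(T_x',T_x),
\end{equation}
which is a case of the Mass Transport Principle \cite{AL}. For $\re\tau>0$,
\begin{equation}\label{rec}
g_o(\tau):=\int\frac{\mu_o(d\lambda)}{\tau+i\lambda}=\frac1{\tau+\sum_{x\sim o}g_x(\tau)} .
\end{equation}
Write $s_o=g_o(t)\in(0,1/t]$. As $t\downarrow0$, we have $ts_o\downarrow\alpha_o$ and $s_o/t\uparrow\beta_o$, where $1/\alpha_o=1+\sum\beta_x$ and $1/\beta_o=\sum\alpha_x$.

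A rooted tree has \emph{type} $+$ if $\alpha_o>0$, type $-$ if $\beta_o<\infty$, and type $\star$ otherwise. It has type $+$ if and only if all children have type $-$. It has type $-$ if and only if the number $\cN^+$ of children of type $+$ is nonzero. By \cite[Section 3.1]{CS},
\[
\hP(+)=1-z_+,\qquad\hP(-)=z_-,\qquad\hP(\star)=z_+-z_-,
\]
where $z_-$ and $z_+$ are the smallest and largest maximizers of $M$; they are exchanged by $1-\hphi$. We also need the following identity from \cite[Section 2.3]{CS}:
\begin{equation}\label{cs}
\int\frac{t\,\mu^\star(d\lambda)}{t^2+\lambda^2}=\EE[s_o;\alpha_o=0]+\EE\Big[\frac{s_o}t\Big(t+\sum_{x:\,\alpha_x=0}s_x\Big);\cN^+\ge2\Big].
\end{equation}

\subsection{A variational principle}

Define
\[
\Phi(L)=\frac12\int\log(\lambda^2+t^2)\,\mu(d\lambda),\qquad\delta=\delta(L)=\int\frac{t^2}{t^2+\lambda^2}\,\mu^\star(d\lambda)>0 .
\]
Then $\Phi'=-m_0-\delta$, so $\Phi$ is convex.

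Let $Z$ be the centered Gumbel variable. Its distribution function is $\theta(x)=\exp(-e^{-x-\gamma_E})$, where $\gamma_E$ is Euler's constant, and $\PP(|Z|\ge x)\lesssim e^{-x}$. A \emph{profile} is a non-decreasing right-continuous map $F\colon\R\to[0,1]$. We set $F^\pm(v)=\EE F(v\mp Z)$ and
\[
\psi(p,h)=\min_{z\in[0,1]}\{p\,\varphi(z)+d(1-z)h\},
\]
\[
\cQ_L(F)=\int_\R\Big(1-\theta(L+v)\,\varphi(F^+(v))-\psi\big(\theta(L-v),1-F^-(v)\big)\Big)dv .
\]
Let $F_L$ be the distribution function of $\log s_o$ under $\hP$.

\begin{prop}[Variational principle]\label{pr:var}
If $F$ is the distribution function of a real random variable that is bounded above, then $\cQ_L(F)\ge2\Phi(L)$. Equality holds for $F=F_L$. Moreover,
\begin{equation}\label{refl}
1-F_L^-(v)=\theta(L-v)\,\hphi\big(F_L^+(-v)\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\nu$ be the law of a bounded variable $s>0$, and put $f_\nu(y)=\EE e^{-ys}$ and $h_\nu(y)=\EE e^{-y/s}$. With $N\sim\pi$ and i.i.d.\ $s_i\sim\nu$, Frullani's formula gives
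\[
\mathcal A(\nu):=\EE\log\Big(t+\sum_{i\le N}s_i\Big)=\int_0^\infty\big(e^{-y}-e^{-ty}\varphi(f_\nu)\big)\frac{dy}y .
\]
Likewise, $\EE\log(1+ss')=\int_0^\infty(1-f_\nu)h_{\nu'}\,dy/y$ for independent $s\sim\nu$ and $s'\sim\nu'$. The symmetric functional $\Psi(\nu,\nu')=\mathcal A(\nu)+\mathcal A(\nu')-d\,\EE\log(1+ss')$ therefore satisfies
\[
\Psi(\nu,\nu')\le Q(\nu'):=\mathcal A(\nu')+\int_0^\infty\big(e^{-y}-\psi(e^{-ty},h_{\nu'})\big)\frac{dy}y .
\]
Let $\mathcal T\nu$ be the image of $\nu$ under one step of (\ref{rec}), with $\tau=t$ and offspring series $\hphi$. Then $h_{\mathcal T\nu}=e^{-ty}\hphi(f_\nu)$. As $\varphi$ is convex, the inequality above is an equality when $\nu'=\mathcal T\nu$. Hence
\[
Q(\nu)\ge\Psi(\mathcal T\nu,\nu)=Q(\mathcal T\nu)\ge\dots\ge\Psi(\mathcal T^n\nu,\mathcal T^{n+1}\nu).
\]
The recursion is monotone, so $\mathcal T^n\nu$ is squeezed between the laws of $s_o$ on two consecutive truncations of the tree. By essential self-adjointness, these converge to the law $\nu_t$ of $s_o$ under $\hP$. Thus $Q(\nu)\ge\Psi(\nu_t,\nu_t)=Q(\nu_t)$.

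Now differentiate $\frac12\Psi(\nu_t,\nu_t)$ in $t$. The terms containing $\partial_ts$, which is bounded by $t^{-2}$, cancel by (\ref{mtp}). What remains is $\EE s_o=d\Phi/dt$. Both functions equal $\log t+o(1)$ as $t\to\infty$, so $\Psi(\nu_t,\nu_t)=2\Phi$.

Finally, if $F$ is the distribution function of $\log s$, then $f_\nu(e^{-v-\gamma_E})=F^+(v)$ and $h_\nu(e^{v-\gamma_E})=1-F^-(v)$. This gives (\ref{refl}). Since $\int(\theta(v)+\theta(-v)-1)\,dv=0$, it also gives $Q(\nu)=\cQ_L(F)$.
\end{proof}

Define the Lipschitz function $V(z)=m_0+1-\varphi(z)-\psi(1,1-z)$. It satisfies
\begin{equation}\label{VM}
V(1-\hphi(z))=m_0-M(z).
\end{equation}
The integrand of $\cQ_L(F)$ can then be written as
\begin{equation}\label{split}
-m_0+\en[F]+q_-+q_+,\qquad\text{where}\quad\en[F]=V(F^-)+\varphi(F^-)-\varphi(F^+).
\end{equation}
The boundary terms are
\[
q_-=(1-\theta(L+v))\varphi(F^+),\qquad q_+=\psi(1,1-F^-)-\psi(\theta(L-v),1-F^-).
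\]
They are Lipschitz in $F^+$ and $F^-$ respectively, and $0\le q_\pm\le e^{-(L\mp v)}$.

\subsection{The gradient term}

The quantity $\cG(F)=\int(\varphi(F^-)-\varphi(F^+))\,dv$ measures the skewness of $Z$. It behaves like $\kappa\int F'^3$.

\begin{lem}[Gradient term]\label{lm:grad}
Suppose that $\varphi'''(z_\star)>0$. There is a random variable $U$, with $\EE e^{|U|/2}<\infty$ and a density bounded below on compact sets, such that the following holds for small $\eta$. If $F$ is a profile with $|F-z_\star|\le\eta$, and $W=\EE F(\cdot-U)$, then
\[
\cG(F)\ge(1-C\eta)\,\kappa\int W'^3 .
\]
If $F$ is also Lipschitz, then $\cG(F)\le(1+C\eta)\,\kappa\int F'^3$.
\end{lem}

\begin{proof}
Write $Z=\sum_{j\ge1}(\cE_j-1)/j$ with i.i.d.\ standard exponentials. Following Lindeberg, we change the signs one at a time. Let $Z_k$ be this sum with its first $k$ signs reversed, and $H_k=\EE F(\cdot-Z_k)$. Then $H_0=F^+$, and $H_k-F^-\to0$ in $L^1$.

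Let $U_k$ be $Z_k$ with its $k$-th term replaced by $(\cE_k-\cE_k')/k$, where $\cE'_k$ is a further independent exponential. Put $W_k=\EE F(\cdot-U_k)$. Differentiating the convolution with an exponential density gives
\[
H_{k-1}(v)=(W_k-W_k'/k)(v+1/k),\qquad H_k(v)=(W_k+W_k'/k)(v-1/k).
\]
Undoing the two translations, we get
\[
\int\big(\varphi(H_k)-\varphi(H_{k-1})\big)=\int\Big(\varphi\big(W_k+\tfrac{W_k'}k\big)-\varphi\big(W_k-\tfrac{W_k'}k\big)-\tfrac2k\varphi'(W_k)W_k'\Big).
\]
By Taylor's formula, the last integrand equals $(1+O(\eta))\,\varphi'''(z_\star)W_k'^3/(3k^3)$. Sum over $k$, and let $U$ be the mixture of the $U_k$ with weights $k^{-3}/\zeta(3)$. Both bounds now follow from Jensen's inequality. The moments $\EE e^{|U_k|/2}$ are bounded, and $U_1$ has a positive continuous density, so $U$ has the stated properties.
\end{proof}

\subsection{Averaging over energies}\label{sec:avg}

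For almost every $E\in\R$, the function $g_o$ has a finite nonzero non-tangential limit at $-iE$. Its real part $f_o(E)$ is a fixed multiple of the density of $\mu_o^\ac$. By (\ref{rec}), $f_o=|g_o|^2\sum_xf_x$. So $\hP(f_o(E)=0)$ is a fixed point of $\hphi$: it is either $1$ or the extinction probability. We define $\Sigma$ as the set of $E$ for which it is less than $1$.

Fix $\sigma\in(0,t)$. Let $\tau=\sigma-i(t-\sigma)\cC$, where $\cC$ is a standard Cauchy variable independent of all trees, and write $\langle\cdot\rangle$ for the average over $\cC$. For each rooted tree, put
\[
X_o=g_o(\tau)/s_o,\qquad\xi_o=\re X_o>0 .
\]
The law of $\tau$ is the harmonic measure of $\{\re\tau>\sigma\}$ seen from $t$. On this half-plane, $g_o$ is bounded and $\log|g_o|$ grows at most logarithmically. Together with (\ref{rec}), this yields
\begin{equation}\label{harm}
\langle\log|X_o|\rangle=0,\qquad\langle X_o^p\rangle=1\quad(0<p<1),\qquad\xi_o\ge|X_o|^2\sum_xs_os_x\xi_x .
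\end{equation}
Since $\sigma|g_o|^2\le\re g_o\le1/\sigma$, we also have $\langle|\log\xi_o|\rangle\le C_\sigma+C|\log s_o|$. This will justify all integrations below. Limits in probability as $t\to0$ refer to the joint law of the trees and $\cC$. They are always meant \emph{uniformly in $\sigma$}.

\begin{lem}[Rigidity]\label{lm:rig}
Let $\mathcal W_t$ be events of positive probability, and allow $\pi$ to depend on $t$. Suppose that, under $\hP(\cdot\,|\mathcal W_t)$,
\[
\xi_o\le(1+o(1))\sum_xs_os_x\xi_x\quad\text{in probability as }t\to0 .
\]
Then $X_o\to1$ in probability under the same law, and $\PP(t\cC\in\Sigma)\to1$.
\end{lem}

\begin{proof}
By (\ref{harm}), $|X_o|\le1+o(1)$ in probability. Since $\re X_o>0$, we have $\langle|X_o|^{3/4}\rangle\le C\re\langle X_o^{3/4}\rangle=C$. So $X_o^{1/2}$ is uniformly integrable, has mean $1$, and lies asymptotically in the unit disc. It must therefore converge to $1$. Letting $\sigma\to0$ before $t\to0$ shows that $f_o(t\cC)/s_o\to1$ in probability.
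\end{proof}

For fixed $\pi$, the last conclusion implies that $\Sigma$ has density $1$ at zero.

We will check the hypothesis through the defect in Jensen's inequality. Let $(p_j)$ be a probability vector, let $\xi_j>0$, and put $\omega(x)=\sqrt{1+x^2}-1$. Then
\begin{equation}\label{jensen}
J:=\log\sum_jp_j\xi_j-\sum_jp_j\log\xi_j\ \gtrsim\ \min(p_1,p_2)\,\omega\big(\log(\xi_1/\xi_2)\big).
\end{equation}
Indeed, $J=\sum_jp_j(u_j-1-\log u_j)$ with $u_j=\xi_j/\sum_kp_k\xi_k$, and $u-1-\log u\gtrsim\omega(\log u)$.

\section{Unimodular Galton--Watson trees}

\subsection{Proof of Theorem \ref{th:crit}}

Assume that (i) holds and $\hphi'(z_\star)=1$. Then $\varphi'''(z_\star)>0$, since otherwise $\hphi(z)=z$ and $M$ is constant. By (\ref{VM}), $V$ is analytic near $z_\star$ and $V(z_\star+u)\sim au^{2r}$. Set $b=3/(2r-3)$, so that $\gamma=2rb=3(b+1)$. For $0\le\ell\le L$, put
\[
\eta_\ell=\max\{F_L(L-\ell)-z_\star,\ z_\star-F_L(\ell-L)\},\qquad\bar\eta_\ell=\max\{\hP(0<\alpha_o\le e^{-\ell}),\ \hP(e^\ell<\beta_o<\infty)\}.
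\]
Thus $|F_L-z_\star|\le\eta_\ell$ on $[\ell-L,L-\ell]$. As $\alpha_o\le ts_o$ and $s_o/t\le\beta_o$, we have $\eta_\ell\le\bar\eta_\ell$, and $\bar\eta_\ell\to0$ as $\ell\to\infty$. Also $\eta_\ell\to\bar\eta_\ell$ as $L\to\infty$, for all but countably many $\ell$.

We first show that the energy is nearly additive.

\begin{lem}[Cutting]\label{lm:cut}
Let $F$ be a profile such that $z=F(x)$ is close to $z_\star$, and put $\rho(x)=\int e^{-|y-x|/4}dF(y)$. Then
\[
\Big|\int\big(\en[F]-\en[F(\cdot\wedge x)]-\en[F(\cdot\vee x)]+V(z)\big)dv\Big|\lesssim\rho(x)^3+|z-z_\star|^{2r}.
\]
\end{lem}

\begin{proof}
Write $F^\pm=z+u^\pm+w^\pm$, where $u^\pm=F(\cdot\wedge x)^\pm-z$ and $w^\pm=F(\cdot\vee x)^\pm-z$. For $v\ge x$, the tails of $Z$ give
\[
|u^\pm(v)|\lesssim\rho(x)e^{-(v-x)},\qquad|w^\pm(v)|\lesssim\rho(x)e^{(v-x)/4}.
\]
The mirror bounds hold for $v\le x$. Both $h=\varphi$ and $h=V$ are Lipschitz on $[0,1]$ and smooth near $z_\star$, so
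\[
h(z+u+w)-h(z+u)-h(z+w)+h(z)=h''(z)uw+O\big(|uw|(|u|+|w|)\big).
\]
The remainders integrate to $O(\rho(x)^3)$. With $Z'$ an independent copy of $Z$,
\[
\int u^\pm w^\pm\,dv=-\iint_{y\le x<y'}\EE\big(y-y'\pm(Z-Z')\big)_+\,dF(y)\,dF(y').
\]
This does not depend on the sign, so the two terms containing $\varphi''(z)$ cancel. The term containing $V''(z)$ is $O(|z-z_\star|^{2r-2}\rho(x)^2)$. We conclude by Young's inequality, since $6r-6\ge2r$.
\end{proof}

The optimal slope at height $u$ will be $S(u)=\big((V(u)+\delta)/(2\kappa)\big)^{1/3}$. The reason is the identity
\begin{equation}\label{young}
V+\delta+\kappa p^3-3\kappa S^2p=\kappa(p-S)^2(p+2S)\ge\kappa|p-S|^3\qquad(p\ge0).
\end{equation}

\begin{lem}[Surgery]\label{lm:surg}
There is $\ell_0$ such that the following holds for $\ell_0\le\ell\le L/8$. Put $F=F_L$, $\eta=\eta_\ell$ and
\[
\cR=\eta^2(\eta^{2r}+\delta)^{2/3}+(\eta/\ell)^3+\eta^{2r}+\delta+e^{-\ell/4}.
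\]
There are points $-x_1,x_2\in[L-2\ell,L-\ell]$ such that, with $F_0(v)=F(x_1\vee v\wedge x_2)$ and $W=\EE F_0(\cdot-U)$,
\begin{align}
\int_{x_1}^{x_2}(V(F)+\delta)\,dv+\kappa\int_\R W'^3dv&\le3\kappa\int_{F(x_1)}^{F(x_2)}S(u)^2du+C\cR,\label{s1}\\
\int_{x_1}^{x_2}|W'-S(W)|^3dv&\lesssim\cR.\label{s2}
\end{align}
\end{lem}

\begin{proof}
The interval $(\ell-L,L-\ell]$ has $dF$-mass at most $2\eta$. Averaging over $|x|\in[L-2\ell,L-3\ell/2]$, we find $x_1,x_2$ with $\rho(x_i)\lesssim\eta/\ell+e^{-\ell/8}$. Let $F_1=F(\cdot\wedge x_1)$ and $F_2=F(\cdot\vee x_2)$.

Apply Lemma \ref{lm:cut} at $x_1$ and then at $x_2$. In (\ref{split}), replace $F$ by $F_1$ inside $q_-$. This costs at most $C\int\min(e^{-L-v},e^{v-x_1})\,dv\lesssim e^{-\ell/2}$. In the same way, replace $F$ by $F_2$ inside $q_+$. Finally, $\int|V(F_0^-)-V(F_0)|\lesssim\eta^{2r}$, because $|V'|\lesssim\eta^{2r-1}$ on the range of $F_0$ and $\|F_0^--F_0\|_1\lesssim\eta$. Altogether,
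\begin{equation}\label{decomp}
\cQ_L(F)=\mathcal A_1+\mathcal A_2+\int_{x_1}^{x_2}(V(F)-m_0)\,dv+\cG(F_0)+O(\cR).
\end{equation}
Here
\[
\mathcal A_1=\int\big(\en[F_1]+q_-[F_1]-m_0\mathbf 1_{v\le x_1}-V(F(x_1))\mathbf 1_{v>x_1}\big)dv
\]
is unchanged when $F_1$, $x_1$ and the endpoint $-L$ are translated together. The term $\mathcal A_2$ is its analogue on the right.

Let $H$ solve $H'=S(H)$, going from $F(x_1)$ to $F(x_2)$ over an interval of length $D$, and constant outside it. Build a profile $\widetilde F$ by substituting $H$ for the middle piece of $F$. The two outer pieces are translated by opposite amounts, and $2\widetilde L=2L+D-(x_2-x_1)$. At its two cut points, $\widetilde F$ has $\rho\lesssim\rho(x_1)+\rho(x_2)+(\eta^{2r}+\delta)^{1/3}$. So (\ref{decomp}) also holds for $\cQ_{\widetilde L}(\widetilde F)$, with the same $\mathcal A_1,\mathcal A_2$ and with $H$ in the middle. By Proposition \ref{pr:var} and the convexity of $\Phi$,
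\[
\cQ_{\widetilde L}(\widetilde F)\ge2\Phi(\widetilde L)\ge\cQ_L(F)-(m_0+\delta)\big(D-(x_2-x_1)\big).
\]
Subtracting the two decompositions gives
\[
\int_{x_1}^{x_2}(V(F)+\delta)+\cG(F_0)\le\int_0^D(V(H)+\delta)+\cG(H)+C\cR .
\]
By (\ref{young}), $\int_0^D(V(H)+\delta+\kappa H'^3)=3\kappa\int S^2du$, and this is $O(\eta(\eta^{2r}+\delta)^{2/3})$. Lemma \ref{lm:grad} now gives (\ref{s1}).

In (\ref{s1}), we may replace $V(F)$ by $V(W)$ at cost $O(\eta^{2r})$. We may also replace $F(x_i)$ by $W(x_i)$ at cost $O((\eta^{2r}+\delta)^{2/3}\rho(x_i))=O(\cR)$. The right-hand integral becomes $3\kappa\int_{x_1}^{x_2}S(W)^2W'$, and (\ref{young}) yields (\ref{s2}).
\end{proof}

\begin{lem}[Upper bounds]\label{lm:up}
For $1\le\ell\le L$, we have $\eta_\ell\lesssim\ell^{-b}$ and $\delta\lesssim L^{-\gamma}$.
\end{lem}

\begin{proof}
We bound the left side of (\ref{s1}) from below. Since $F$ is monotone, $\int V(F)\gtrsim\ell\eta_{4\ell}^{2r}$. One of the two intervals $\{L-4\ell\le|v|\le L-2\ell\}$ has $dF_0$-mass at least $\eta_{2\ell}-\eta_{4\ell}$. By H\"older's inequality, $\int W'^3\gtrsim(\eta_{2\ell}-\eta_{4\ell})^3/\ell^2$. Also $x_2-x_1\ge L$.

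On the right side, use $C\eta\delta^{2/3}+C\delta\le\delta L/2+C'\eta^3/L^2$ and $2r\ge1+4r/3$. We obtain
\begin{equation}\label{iter}
\ell\eta_{4\ell}^{2r}+\delta L+\frac{(\eta_{2\ell}-\eta_{4\ell})^3}{\ell^2}\lesssim\eta_\ell^{1+4r/3}+\eta_\ell^3(\ell^{-3}+L^{-2})+e^{-\ell/4}.
\end{equation}
Multiplying by $\ell^{\gamma-1}$ shows that $y_\ell=\ell^b\eta_\ell$ satisfies $y_{4\ell}^{2r}\lesssim1+y_\ell^{1+4r/3}+y_\ell^3$. Both exponents on the right are less than $2r$. Hence $y_\ell$ is bounded along $\ell=4^j\ell_0$, and so for all $\ell\le L$ by monotonicity. Taking $\ell=L/8$ in (\ref{iter}) bounds $\delta$.
\end{proof}

In particular, $\cR\lesssim\ell^{-\gamma}+\ell^{1-\gamma-b}=o(\ell^{1-\gamma})$. Next we show that the exponent $b$ is attained.

\begin{lem}[Non-degeneracy]\label{lm:nondeg}
We have $\limsup_{\ell\to\infty}\ell^b\bar\eta_\ell>0$.
\end{lem}

\begin{proof}
Suppose not. Let $u_j=\bar\eta_{2^j\ell_1}$, with $\ell_1$ large and outside a countable set. Letting $L\to\infty$ in (\ref{iter}) gives
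\[
u_{j+1}-u_{j+2}\le\eps_ju_j+e^{-2^j},\qquad\text{with }\eps_j\downarrow0 .
\]
Summing, we see that the finite numbers $M_j=\sup_{i\ge j}2^{b(i-j)}u_i$ satisfy $M_{j+1}\lesssim\eps_jM_j+e^{-2^j}$. They therefore decay faster than any geometric sequence. In particular, $\bar\eta_\ell=O(\ell^{-5})$. We show that this is impossible.

Put $R=1/\alpha_o$. For $\lambda>0$, define
\[
p=\hE[1-e^{-\lambda R};+],\qquad q=\hE[1-e^{-\lambda\beta_o};-],\qquad p_2=\hE\big[1-e^{-\lambda R_1R_2/(R_1+R_2)};+,+\big],
\]
where $p_2$ involves two independent trees. Our assumption gives $p(\lambda)=O(|\log\lambda|^{-5})$ as $\lambda\to0$.

Let $a_2=\hphi''(z_\star)/2>0$. The recursion for $\alpha_o$ and the monotonicity of $\hphi''$ give
\[
1-z_\star-p=e^{-\lambda}\hphi(z_\star-q)\le1-z_\star-q+a_2q^2 .
\]
Keeping only the cases $\cN^+=1,2$ in the recursion for $\beta_o$ gives $q\ge p+a_2p_2$. Hence $a_2p_2\le q-p\le a_2q^2$. For small $\lambda$, it follows that $p_2-p^2\le q^2-p^2\lesssim p^3$.

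Integrate this against $d\lambda/\lambda$ on $(0,\eps)$. Write $y_i=\eps R_i$ with $y_1\le y_2$, and $k=1+y_1/y_2$. Let $h(y)=\int_0^y(1-e^{-u})\,du/u$. The left side is the expectation of
\[
h(ky_2)-h(y_2)-h(y_1)+h(y_1/k)=\int_1^k\big(e^{-y_1/u}-e^{-y_2u}\big)\frac{du}u\ge e^{-y_1-y_2}\int_1^k\Big(y_2-\frac{y_1}{u^2}\Big)du .
\]
The last integral equals $y_1y_2/(y_1+y_2)$. So the whole expression is at least $y_1y_2e^{-2y_1-2y_2}$. Consequently,
\[
\big(\eps p'(2\eps)\big)^2\lesssim\int_0^\eps p^3\,\frac{d\lambda}\lambda\le p(2\eps)^{5/2}\int_0^1\sqrt p\,\frac{d\lambda}\lambda .
\]
The last integral is finite, so $\lambda p'(\lambda)\lesssim p(\lambda)^{5/4}$ near $0$. As $p>0$, integration gives $p(\lambda)\gtrsim|\log\lambda|^{-4}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
\emph{Scaling limits.} Let $\ell_n\to\infty$ and $L_n/\ell_n\to\Lambda\in[1,\infty]$. By Lemma \ref{lm:up} and Helly's theorem, we may pass to a subsequence along which
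\[
\ell_n^b\big(F_{L_n}(L_n-\ell_nx)-z_\star\big)\to w(x)\quad(0<x<2\Lambda),\qquad\ell_n^\gamma\,\delta(L_n)\to\Delta .
\]
Note that $\Delta=0$ if $\Lambda=\infty$. Apply (\ref{s2}) with $\ell=\eps\ell_n$ for arbitrarily small $\eps$. We have $\cR=o(\ell^{1-\gamma})$ and $\|W-F_0\|_1\lesssim\eta_\ell$. So, in the sense of distributions and hence classically,
\begin{equation}\label{ode}
w'=-\Big(\frac{aw^{2r}+\Delta}{2\kappa}\Big)^{1/3}\qquad\text{on }(0,2\Lambda).
\end{equation}
The smoothed profiles $F^\pm_{L_n}$ have the same scaling limit $w$. By (\ref{refl}) and $\hphi'(z_\star)=1$, we also get $\ell_n^b\big(z_\star-F_{L_n}(\ell_nx-L_n)\big)\to w(x)$. Hence $\ell_n^b\eta_{\ell_nx}\to w(x)$ for $x<\Lambda$. If $\Lambda=1$, it also follows that $w(1)=0$.

\emph{A lower bound.} Suppose $\Lambda=\infty$. Then $w\ge0$. By (\ref{ode}), either $w=0$ or $w(x)=w_*(x+x_0)^{-b}$, where $x_0\ge0$ and $w_*>0$ depends only on $\pi$. Thus $x^bw(x)$ is zero, or equal to $w_*$, or strictly increasing.

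Using Lemma \ref{lm:nondeg}, fix $0<c_1<\min(w_*,\limsup\ell^b\bar\eta_\ell)$. No such limit $w$ can satisfy $w(1)\ge c_1\ge2^bw(2)$. By compactness, there are therefore $\ell_1$ and $\eps_1>0$ such that
\[
\ell^b\eta_\ell\ge c_1\ \Longrightarrow\ (2\ell)^b\eta_{2\ell}\ge c_1\qquad\text{whenever }\ell_1\le\ell\le\eps_1L .
\]
The premise holds at some fixed $\ell_2\ge\ell_1$ for all large $L$. By induction, $\eta_\ell\ge c_1(2\ell)^{-b}$ for $\ell_2\le\ell\le\eps_1L$.

\emph{Conclusion.} Now take $\ell_n=L_n$. The limit $w$ solves (\ref{ode}) with $w(1)=0$, and $w(0+)=\infty$ by the lower bound. This forces $\Delta>0$ and
\[
1=\int_0^\infty\Big(\frac{2\kappa}{au^{2r}+\Delta}\Big)^{1/3}du=(K/\Delta)^{1/\gamma}.
\]
Hence $\delta(L)\sim KL^{-\gamma}$. For all $t,\eps>0$,
\[
\delta-t^2/\eps^2\le\mu^\star(I_\eps)\le(1+\eps^2/t^2)\,\delta .
\]
Take $t=\eps|\log\eps|^{-\gamma}$ on the left and $t=\eps|\log\eps|$ on the right.
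\end{proof}

\subsection{Proof of Theorem \ref{th:super}}

Assume (iii), and put $\lambda_\pm=\hphi'(z_\pm)$. We first construct the resolvent at $t=0$.

\begin{lem}[Tightness]
Under $\hP(\cdot\,|\star)$, the variables $\log s_o$ are tight as $t\to0$.
\end{lem}

\begin{proof}
Let $F_\infty$ be a vague limit of $F=F_L$ along a sequence $L\to\infty$. Put $z'=F_\infty(-\infty)$ and $z''=F_\infty(+\infty)$. By (\ref{refl}), the map $1-\hphi$ exchanges $z'$ and $z''$.

Choose $x=x(L)\to\infty$ so slowly that $L-x\to\infty$ and $F(x+u)\to z''$ for each fixed $u$. Delete the interval $[x,x+1)$. That is, set $\widetilde F(v)=F(v-\frac12)$ for $v<x+\frac12$, and $\widetilde F(v)=F(v+\frac12)$ otherwise.

Compare the integrands of $\cQ_{L-1/2}(\widetilde F)$ and $\cQ_L(F)$ at corresponding points. At distance $u$ from the deleted interval, their difference is $O(e^{-u})$ and tends to $0$. On the deleted interval, the integrand of $\cQ_L(F)$ tends to $V(z'')-m_0$. By dominated convergence and Proposition \ref{pr:var},
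\[
m_0-V(z'')\ge\limsup\big(2\Phi(L-\tfrac12)-2\Phi(L)\big)\ge m_0 .
\]
By (\ref{VM}), $z'$ maximizes $M$. As $z'\le z''$, we get $(z',z'')=(z_-,z_+)$. The mass $z_-$ escaping to $-\infty$ is exactly that of type $-$. The mass $1-z_+$ escaping to $+\infty$ is exactly that of type $+$.
\end{proof}

\begin{lem}[Integrability]\label{lm:int}
The means $\hE[\beta_o;-]$ and $\hE[1/\alpha_o;+]$ are finite. Under $\hP(\cdot\,|\star)$, the variables $s_o$ and $1/s_o$ are uniformly integrable as $t\to0$.
\end{lem}

\begin{proof}
Fix $\eps>0$ with $\lambda_\pm(\lambda_\mp+\eps)<1$. By (\ref{rec}),
\[
\hE[1/(ts_o);+]=1-z_++\lambda_-\hE[s_o/t;-].
\]
If $s_o/t>u$, then every child of type $+$ has $1/(ts_x)>u$. Put $p_u=\hP(1/(ts_o)>u,+)$. Since $ts_o\ge\alpha_o$, this is uniformly small for large $u$. So for $u\ge u_0$,
\[
\hP(s_o/t>u,-)\le\hphi(z_++p_u)-\hphi(z_+)\le(\lambda_++\eps)p_u .
\]
Thus $\hE[s_o/t;-]\le u_0+(\lambda_++\eps)\hE[1/(ts_o);+]$. Both means are finite for $t>0$, so they are bounded as $t\to0$. This proves the first claim.

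For type $\star$, the same argument and tightness give, for large $u$ and small $t$,
\[
\hE[(s_o-u)_+;\star]\le(\lambda_-+\eps)\,\hE[(1/s_o-u)_+;\star],\qquad\hE[1/s_o;\star]\le\lambda_+\hE[s_o;\star]+O(t).
\]
So the means of $s_o$ and $1/s_o$ are bounded. Let $\Delta=\lim_{u\to\infty}\limsup_{t\to0}\hE[(s_o-u)_+;\star]$, and define $\Delta'$ likewise for $1/s_o$. Then $\Delta\le(\lambda_-+\eps)\Delta'$.

On the event $\star$, for any $u$, the variable $1/s_o$ is at most $\sum_{x\text{ of type }\star}(s_x-u)_+$ plus an integrable variable independent of $t\le1$. Hence $\Delta'\le\lambda_+\Delta$, and so $\Delta=\Delta'=0$.
\end{proof}

Under $\PP$, call a neighbor $x$ \emph{active} if $T_x$ and $T_x'$ both have type $\star$. If one neighbor is active, then so are all neighbors of type $\star$. With positive probability, at least three neighbors are active. Otherwise $\hphi$ would be affine, which (iii) excludes.

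Suppose that the active neighbors carry positive numbers $s_x$, and that $1/s_x'=\sum_{y\ne x}s_y$. All sums here run over active neighbors. Put
\[
w_x=\frac{s_xs_x'}{(1+s_xs_x')^2},\qquad p_{xy}=s_x's_y\quad(y\neq x).
\]
Then $\sum_yp_{xy}=1$, and $w_xp_{xy}=s_xs_y/(\sum s)^2$ is symmetric. If $(s_x,h_x)$ and $(s_x',h_x')$ obey the symmetry (\ref{mtp}), we deduce
\begin{equation}\label{bal}
\EE\sum_xw_x\sum_{y\ne x}p_{xy}h_y=\EE\sum_xw_xh_x=\EE\sum_xw_xh_x' .
\end{equation}

\begin{lem}[Convergence]
Under $\hP(\cdot\,|\star)$, the variable $s_o$ converges in $L^1$ to a limit $s_o^0>0$, and $\log s_o\to\log s_o^0$ in $L^1$.
\end{lem}

\begin{proof}
Let $(s,\tilde s)$ be a weak limit point of $(g_o(t),g_o(\tilde t))$ as $t,\tilde t\to0$. Children of type $-$ contribute nothing in the limit, so its law solves the recursion at $t=0$. Attach i.i.d.\ copies to the active neighbors, and put $k=\tilde s/s$. Then $1/k_x'=\sum_yp_{xy}k_y$. By Jensen's inequality, $k_x'\le\sum_yp_{xy}/k_y$. Using (\ref{bal}) twice,
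\[
\EE\sum_xw_xk_x\le\EE\sum_xw_x/k_x=\EE\sum_xw_xk_x .
\]
These terms are finite, since $w_xk_x\le\tilde s_xs_x'$. So Jensen's inequality is almost surely an equality. On the event of at least three active neighbors, this forces two independent copies of $k$ to coincide. Hence $k$ is constant, and the recursion gives $k=1$. So $s_o$ is Cauchy in probability, and Lemma \ref{lm:int} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:super}]
\emph{The set $\Sigma$.} Use the weights $w_x,p_{xy}$ built from $s^0$. Put $\xi^0=\re g(\tau)/s^0$ and $h=\langle\log\xi^0\rangle$. Let $J_x$ be the defect (\ref{jensen}) of $(\xi_y^0)_{y\ne x}$ for the weights $p_{xy}$. By (\ref{rec}) and (\ref{harm}),
\[
h_x'\ge2\log(s_x'/s_x^{0\prime})+\sum_yp_{xy}h_y+\langle J_x\rangle .
\]
Multiply by $w_x$, sum, and apply (\ref{bal}). The terms containing $h$ cancel, leaving
\[
\EE\sum_xw_x\langle J_x\rangle\le2d\,\hE\big[|\log(s_o/s_o^0)|;\star\big]\longrightarrow0 .
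\]
By (\ref{jensen}), $\xi_1/\xi_2\to1$ in probability for two independent trees of type $\star$ and the same $\tau$.

Now take a tree of type $\star$. Compare it, and each of its subtrees $T_x$ of type $\star$, with one independent reference tree. This gives $\xi_o/\xi_x\to1$. Moreover, $\sum_{x\text{ of type }\star}s_os_x\to1$. So Lemma \ref{lm:rig} applies. The set $\Sigma$ has density $1$ at zero, and $g_o(\tau)\to s_o^0$ in probability under $\hP(\cdot\,|\star)$.

\emph{The density.} Under $\PP$, define $s_o^0=1/\sum_{x\text{ of type }\star}s_x^0$ on the event $\star$. On this event, $s_o$ is at most $1/s_x$ for the first child $x$ of type $\star$, so it is uniformly integrable. On the event $-$, we have $s_o/t\le\beta_o\le1/\alpha_x$ for the first child $x$ of type $+$. Given the types of the children, this bound is independent of the other subtrees. The last two lemmas therefore allow us to pass to the limit in (\ref{cs}):
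\begin{equation}\label{limit}
\int\frac{t\,\mu^\star(d\lambda)}{t^2+\lambda^2}\longrightarrow\Lambda:=\EE[s_o^0;\star]+\EE\Big[\beta_o\sum_{x\text{ of type }\star}s_x^0\,;\cN^+\ge2\Big]\in(0,\infty).
\end{equation}
Loomis' theorem \cite{Loo} states that a positive measure whose Poisson integral has a radial limit has a symmetric derivative equal to that limit. So $\mu^\star(I_\eps)/\eps$ converges to some $\rho\in(0,\infty)$.

\emph{The singular part.} We have $\EE f_o(t\cC)=\int t(t^2+\lambda^2)^{-1}\mu^\ac(d\lambda)$. It suffices to prove that the lower limit of this quantity is at least $\Lambda$. Indeed, (\ref{limit}) then gives $(\mu^\star-\mu^\ac)(I_t)=o(t)$.

The function $g_o-\alpha_o/\tau$ has non-negative real part, and its value at $t$ is $o(1/t)$. As in (\ref{harm}), $\langle|g_o-\alpha_o/\tau|^{1/2}\rangle=o(t^{-1/2})$. So $\tau g_o\to\alpha_o$ in probability. By (\ref{rec}), $g_o/\tau\to\beta_o$ on the event $-$, and $g_o\to s_o^0$ on the event $\star$. The latter accounts for the first term of $\Lambda$.

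For the second term, write $T_{x\to y}$ for the component of $x$ after removing the edge $xy$. Let $\mathcal B$ be the set of vertices $y$ with at least two subtrees $T_{x\to y}$ of type $+$. For $y\in\mathcal B$, the spectral theorem shows that $(t+iA)^{-1}\mathbf 1_y$ converges in $\ell^2$ to a vector $u_y$ with $\|u_y\|^2=\beta_y<\infty$. Along the path $y=y_0,\dots,y_k=o$, the product formula for the resolvent of a tree gives
\[
|u_y(o)|=\lim_{t\to0}s_y\prod_{j=1}^ks_{y_j\to y_{j-1}}=\lim_{t\to0}s_o\prod_{j=0}^{k-1}s_{y_j\to y_{j+1}} .
\]
In the first product, $s_y\le t\beta_y$, and any two consecutive factors have product at most $1$. Suppose that $u_y(o)\ne0$. Then $k$ is odd, and $T_{y_j\to y_{j-1}}$ has type $+$ for odd $j$, hence type $-$ for even $j$. Since $y\in\mathcal B$, induction shows that the reversed subtrees $T_{y_j\to y_{j+1}}$ have types $-,+,\dots,-$, and that $\alpha_o>0$.

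This has two consequences. First, $|g_o\prod_jg_{y_j\to y_{j+1}}|\to|u_y(o)|$ in probability. Second, a neighbor $x$ of $y$ with $T_{x\to y}$ of type $\star$ is the first vertex of type $\star$ on its path from $o$. So none of these vertices $x$ is an ancestor of another. Iterating $\re g_o\ge|g_o|^2\sum_x\re g_x$, we find that $\re g_o(\tau)$, and therefore $f_o(t\cC)$, is asymptotically at least
\[
\sum_{y\in\mathcal B}|u_y(o)|^2\sum_{x:\,T_{x\to y}\text{ of type }\star}s^0_{x\to y}
\]
in probability. This variable vanishes on the event $\star$. By the Mass Transport Principle and $\|u_y\|^2=\beta_y$, its mean is the second term of $\Lambda$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:below}}

Here $\pi$ is Poisson with mean $c\in[2,3]$, so $\PP=\hP$. All constants are uniform in $c$. There is no longer a solution at $t=0$ to compare with. We instead apply the previous argument at $t>0$, with a slowly varying cutoff. Put
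\[
Y=\log s,\qquad\rho=L^{-4},\qquad\eps=L^{-1/2},\qquad\chi(x)=e^{-\eps|\log x|}.
\]
Call a quantity \emph{negligible} if it is $O(L^Ce^{-\sqrt L/4})$.

On a finite tree with $n$ vertices, $s_o=Z_{T-o}/Z_T$, where $Z_T$ is the sum over matchings of $t^{\#\{\text{unmatched vertices}\}}$. The lowest powers of $t$ in these two polynomials differ by one, and there are at most $2^n$ matchings. So $|Y_o|\ge L-n\log2$. The size of a finite tree has an exponential tail, whence
\begin{equation}\label{fin}
\PP(T\text{ finite},\ |Y_o|\le3L/4)\lesssim e^{-L/C}.
\end{equation}

\begin{lem}[Local mass]\label{lm:local}
There is $K_0\ge1$ such that the following holds for all large $L$, and all $c$ in a neighborhood of $e$ depending on $L$. Every interval $A_k=[kK_0,(k+1)K_0)$ contained in $[-L/2,L/2]$ satisfies
\[
\rho\le\PP(Y_o\in A_k,\ T\text{ infinite})\le\PP(Y_o\in A_k)\lesssim\rho .
\]
\end{lem}

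\begin{proof}
Let $c=e$ and take $\ell=L/8$ in (\ref{s2}). Then $\cR\lesssim\rho^3$. Moreover $S(W)\asymp\rho$, because $\delta\asymp L^{-12}$. So $\int W'\lesssim\rho$ over each unit interval in $[-2L/3,2L/3]$. The density of $U$ is bounded below on $[-1,1]$, so these intervals have $dF_L$-mass $O(\rho)$. It follows that $|W-F_L|\lesssim\rho$ on $[-L/2,L/2]$.

By (\ref{s2}) and H\"older's inequality, $\int_{A_k}W'\ge(K_0/C-CK_0^{2/3})\rho$. For $K_0$ large, the interior of $A_k$ thus has $dF_L$-mass at least $3\rho$. For fixed $L$, the law of $s_o$ is weakly continuous in $c$, by the squeezing used in Proposition \ref{pr:var}. We conclude using (\ref{fin}).
\end{proof}

From now on, $c$ lies in this neighborhood. Take two independent infinite trees, conditioned on $Y_1\in A_k$ and $Y_2\in A_l$, and let $D_{kl}=\EE\langle|\log(\xi_1/\xi_2)|\rangle$. These numbers satisfy the triangle inequality. Put $D_k=D_{k,k+1}$ and $\chi_k=e^{-\eps K_0|k|}$.

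\begin{lem}[Flatness]\label{lm:flat}
For fixed $k$ and $l$, we have $D_{kl}\to0$ as $L\to\infty$, uniformly in $c$ and $\sigma$.
\end{lem}

\begin{proof}
\emph{Step 1: a crude bound.} Put $r=\re g(\tau)$, and condition the tree to be infinite. Let $n\ge1$ be the number of infinite subtrees $T_x$, and let the sum below run over them. By (\ref{rec}),
\[
\log r_o\ge2\log|g_o|+\frac1n\sum_x\log r_x+\frac12\mathbf 1_{n=2}|\log(r_1/r_2)| .
\]
Given $n$, these subtrees are i.i.d.\ with the same law as the whole tree. The terms in $\log r$ thus cancel in expectation. Also $\langle\log|g_o|\rangle=Y_o$ and $\EE|Y_o|\lesssim L$. For two independent infinite trees, we obtain
\begin{equation}\label{crude}
\EE\langle|\log(\xi_1/\xi_2)|\rangle\lesssim L .
\end{equation}

\emph{Step 2: a sum rule.} Now call $x$ active if $T_x$ and $T_x'$ are both infinite. Sums below run over active neighbors. Put
\[
w_x=\frac{s_xs_x'}{(1+s_xs_x')^2}\,\chi(s_x)\chi(s_x'),\qquad S_x=\sum_{y\ne x}s_y,\qquad h=\langle\log\xi\rangle .
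\]
Let $J_x$ be the defect (\ref{jensen}) of $(\xi_y)_{y\ne x}$ for the weights $s_y/S_x$. By (\ref{harm}),
\[
h_x'\ge\log(s_x'S_x)+\sum_{y\ne x}\frac{s_y}{S_x}h_y+\langle J_x\rangle .
\]
By (\ref{mtp}), $\EE\sum w_x(h_x'-h_x)=0$. Therefore
\begin{equation}\label{sum}
\EE\sum_xw_x\langle J_x\rangle\le\EE\sum_xw_x\log\frac1{s_x'S_x}+\EE\sum_{x\ne y}w_x\frac{s_y}{S_x}(h_x-h_y).
\end{equation}

We bound the left side from below. Keep only the event that the root has exactly three children, all with infinite subtrees, two with $Y\in A_k$ and one with $Y\in A_{k+1}$. This event has probability of order $\rho^3$. On it, $w_x\asymp\chi_k^2$ and $s_y/S_x\asymp1$. By (\ref{jensen}) and the convexity of $\omega$,
\begin{equation}\label{cost}
\EE\sum_xw_x\langle J_x\rangle\gtrsim\rho^3\sum_{|k|K_0\le L/3}\chi_k^2\,\omega(D_k).
\end{equation}

\emph{Step 3: finite subtrees.} Write $R=1/s_o=R_f+R_\infty$, where $R_\infty$ is the sum of $s_x$ over the infinite subtrees. By (\ref{fin}), $|\log R_f|\ge L/3$ outside an event of exponentially small probability. So $\chi(R_f)$ has negligible $L^2$ norm. Note also that
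\begin{equation}\label{chi}
\chi(u)R_f/u\le\chi(R_f)\qquad\text{for }u\ge R_f .
\end{equation}
The inequality $-\log v\le(1-v)(1-\log v)$ on $(0,1]$ and (\ref{chi}) give
\[
\chi(R)\log(R/R_\infty)\le\chi(R_f)\big(1+\log(R/R_\infty)\big).
\]
On $\{R_\infty>0\}$, the last logarithm has $L^2$ norm $O(L)$. By (\ref{mtp}) and Cauchy--Schwarz, the first term on the right of (\ref{sum}) is negligible.

For the second term, use Mecke's formula: apart from $T_x$ and $T_y$, the subtrees form an independent copy of the Poisson family. The term equals $c^2\,\EE[N(s_1,s_2)(h_1-h_2);T_1,T_2\text{ infinite}]$, where
\[
N(s_1,s_2)=\chi(s_1)\,\EE\Big[\frac{s_1s_2\,\chi(s_2+R)}{(s_1+s_2+R)^2}\cdot\frac{s_2+R}{s_2+R_\infty}\Big].
\]
Let $N_0$ be the same expression without the last ratio. By (\ref{chi}), $0\le N-N_0\le\EE\chi(R_f)$. So (\ref{crude}) allows us to replace $N$ by $N_0$, with a negligible error. Since $N_0\le\chi(s_1)\chi(s_2)$, we may also restrict to $|Y_1|,|Y_2|\le L/4$.

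\emph{Step 4: the cutoff.} Only the antisymmetric part of $N_0$ contributes. For $s_1\le s_2$ and $\eps\le1/8$,
\begin{gather*}
\Big|\frac{\chi(s_2+R)}{\chi(s_2)}-\frac{\chi(s_1+R)}{\chi(s_1)}\Big|\lesssim\eps\min\Big\{\frac R{s_1},\Big(\frac R{s_1}\Big)^{1/4}\Big\},\\
\frac{s_1s_2}{(s_1+s_2+R)^2}\le\frac{s_1}{s_2}\min\Big\{1,\Big(\frac{s_2}R\Big)^{1/2}\Big\}.
\end{gather*}
The product of these bounds is at most $\eps(s_1/s_2)^{1/2}e^{-|\log R-Y_1|/4}$. Since $\log R=-Y_o$, Lemma \ref{lm:local} shows that the last factor has mean $O(\rho)$. Hence
\[
|N_0(s_1,s_2)-N_0(s_2,s_1)|\lesssim\eps\rho\,\chi(s_1)\chi(s_2)\,e^{-|Y_1-Y_2|/2}.
\]
Up to a negligible error, the right side of (\ref{sum}) is thus at most
\[
C\eps\rho^3\sum_{k,l}\chi_k^2e^{-|k-l|/4}D_{kl}\lesssim\eps\rho^3\sum_{|k|K_0\le L/3}\chi_k^2D_k .
\]
Here $k,l$ index the intervals that meet $[-L/4,L/4]$, and we used the triangle inequality. Comparing with (\ref{cost}) gives
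\[
\sum\chi_k^2\,\omega(D_k)\le C\eps\sum\chi_k^2D_k+o(\eps).
\]
The $D_k$ are finite by (\ref{crude}). Moreover, $C\eps D\le\omega(D)/2+C'\eps^2$ for small $\eps$, and $\sum\chi_k^2\lesssim1/\eps$. Hence $\sum\chi_k^2\omega(D_k)\lesssim\eps$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:below}]
Let $L\to\infty$, with any $c=c(L)$ in the neighborhood given by Lemma \ref{lm:local}. Take $\mathcal W_t=\{T\text{ infinite},\ Y_o\in A_0\}$, which has probability at least $\rho$. Let $\bar\xi$ be the value of $\xi$ on an independent tree conditioned on $\mathcal W_t$. By Lemma \ref{lm:flat}, $\xi_o/\bar\xi\to1$ in probability given $\mathcal W_t$.

On $\mathcal W_t$, all children have $Y_x\le0$. Fix $K_1$ and $\eps_1>0$. By Lemmas \ref{lm:local} and \ref{lm:flat} and by (\ref{fin}), the expected number of children with $Y_x\in[-K_1,0]$ and $|\log(\xi_x/\bar\xi)|>\eps_1$ is $o(\rho)$. Given $\mathcal W_t$, there is therefore no such child, with probability tending to $1$.

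The other children carry little weight. By Lemma \ref{lm:local},
\[
\EE\Big[\sum_{x:\,Y_x<-K_1}s_os_x\,\Big|\,\mathcal W_t\Big]\le\frac{c\,e^{K_0}}\rho\,\EE[s_o;Y_o<-K_1]\lesssim e^{-K_1}+o(1).
\]
Finally, $\sum_xs_os_x=1-ts_o\to1$ on $\mathcal W_t$. Since $K_1$ and $\eps_1$ are arbitrary, the hypothesis of Lemma \ref{lm:rig} holds. Thus $\PP(t\cC\in\Sigma)\to1$ for every admissible choice of $c(L)$.

The choice $c(L)=e$ gives the first claim. If $\Sigma$ were null for values of $c$ arbitrarily close to $e$, we could choose $c(L)$ among those values and reach a contradiction. This gives the second claim.
\end{proof}

\end{document}
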